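\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta_{e_1}}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{The Boltzmann shock wave at infinite Mach number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study planar shock waves of the Boltzmann equation, which are also electrically neutral shock waves of the two-species Vlasov-Poisson-Boltzmann system, as the Mach number tends to infinity. For hard spheres we prove the structure conjectured by Grad in 1969. The density, all velocity moments and the thickness of the shock stay bounded. Along subsequences the profiles converge, uniformly on the line, to an infinitely strong shock. Every such shock is the sum of a Dirac mass at the upstream velocity, whose weight decreases from $1$ to $0$, and a function which belongs to $L^p$ exactly for $p<3$. We also show that this decomposition is impossible for kernels without angular cutoff and for cutoff Maxwell molecules. The entropy production diverges in the limit, and the proof replaces it by an entropy inequality localized in velocity.
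\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Problem}
A plasma of two species with equal masses and opposite charges is governed by the Vlasov-Poisson-Boltzmann system
\begin{equation}\label{VPB}
\pa_tF^\pm+v\cdot\nabla_xF^\pm\pm E\cdot\nabla_vF^\pm=Q(F^++F^-,F^\pm),\qquad
\nabla_x\cdot E=\int(F^+-F^-)\,dv,
\end{equation}
where $E$ is a gradient and
$$
Q(F,G)(v)=\int_{\R^3}\int_{\mathbb S^2}B\,[F(v_*')G(v')-F(v_*)G(v)]\,d\sigma dv_*,\qquad
v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .
$$
Here $d\sigma$ has total mass one. Except in Proposition \ref{prop.other} we take hard spheres, $B=|v-v_*|$.

Near a Maxwellian, \eqref{VPB} is well understood; see Guo \cite{Guo} for hard spheres and Duan-Liu \cite{DL} for soft potentials without angular cutoff. The basic solutions far from a single Maxwellian are shock waves. When $F^+=F^-$ the field vanishes, and shock waves of \eqref{VPB} are those of the Boltzmann equation. Weak ones are stable under charged perturbations, by Li-Wang-Yang-Zhong \cite{LWYZ}. Weak Boltzmann shocks were constructed in \cite{NT,CN,LY,MZ}, and more recently for the Landau equation \cite{ABN}, for non cutoff hard potentials \cite{Wy} and for mixtures \cite{DLZ}. All of these works require the Mach number to be close to $1$. Large shocks are described in \cite{ABN} as a long-term goal of the theory; they are known for simplified kinetic models \cite{Go,CS}.

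This paper treats the opposite end of the scale. In 1969 Grad \cite{Gr} conjectured that the shock profile has a limit as the Mach number tends to infinity, and that the limit is a multiple of the Dirac mass at the upstream velocity plus a comparatively regular function. In other words, part of the incoming cold beam is still intact at every depth in the shock. Caflisch \cite{Ca} solved a perturbative half-space problem for solutions of this form, which describes the cold end. Computations for hard spheres by Cercignani-Frezzotti-Grosfils \cite{CFG} and Takata-Aoki-Cercignani \cite{TAC} support the conjecture, and indicate that the remainder is itself singular at the upstream velocity. We know of no earlier proof that an infinitely strong shock exists, nor of any estimate for Boltzmann profiles which is uniform in the Mach number. We prove both, together with Grad's decomposition.

\subsection{Reformulation}
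Put $F^\pm=F/2$, $E=0$, and work in the frame of the shock. The problem becomes
\begin{equation}\label{eq}
v_1\pa_xF=Q(F,F),\qquad F(x)\to M_\pm\ \text{ as }x\to\pm\infty .
\end{equation}
The flux $J=(j_0,j_1,j_2)=\int v_1(1,v_1,|v|^2)F$ does not depend on $x$. The Maxwellian
$M_{[\rho,u,T]}=\rho(2\pi T)^{-3/2}e^{-|v-ue_1|^2/2T}$
has flux $(\rho u,\rho(u^2+T),\rho u(u^2+5T))$, so $4j_0u^2-5j_1u+j_2=0$. Hence at most two such Maxwellians share a flux with $j_0\neq0$. By scaling, the end states of a shock are
\begin{equation}\label{RH}
M_-=M_{[1,1,\eps]},\qquad M_+=M_{[\rho_+,u_+,T_+]},\quad
u_+=\frac1{\rho_+}=\frac{1+5\eps}4,\quad T_+=\frac{(3-\eps)u_+}4,
\end{equation}
with $0<\eps<3/5$. Their common flux is $J_\eps=(1,1+\eps,1+5\eps)$, and the Mach number is $\sqrt{3/(5\eps)}$. The unit of length is a fixed multiple of the upstream mean free path. Infinite Mach number means
$$
\eps=0,\qquad M_-=\de,\qquad M_+=M_{[4,1/4,3/16]}.
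$$

\begin{Definition}\label{def}
A \emph{bounded solution} on $\R$ or on $[0,\infty)$ is a weakly continuous family $F(x)$ of nonnegative measures on $\R^3$ with the following properties. Each $F(x)$ is axisymmetric, that is, invariant under rotations about $e_1$, and gives no mass to $\{v_1=0\}$. For every $k$, $\sup_x\int\vv^kF(x)<\infty$. For every continuous $\varphi$ of polynomial growth, $\frac d{dx}\int v_1\varphi F=\int\varphi\,Q(F,F)$.

A \emph{profile} is a bounded solution on $\R$ which converges weakly to $M_\pm$ as $x\to\pm\infty$. We always translate it so that its density at $x=0$ is $(1+\rho_+)/2$.
\end{Definition}

\subsection{Basic properties of $Q$}
Write $z=v-v_*$ and $R^2=|v|^2+|v_*|^2$. Let $\Sigma_{v,v_*}$ be the uniform probability measure on the sphere with diameter $[v,v_*]$. Then $Q(F,F)=Q^+(F,F)-\nu F$, where
$$
Q^+(F,G)=\iint|z|\,\Sigma_{v,v_*}F(dv_*)G(dv),\qquad \nu(v)=\int|z|F(dv_*).
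$$
Note that $Q^+$ is symmetric and has no atoms. We use four classical facts.

\begin{enumerate}
\item[(i)] For a unit vector $e$,\begin{equation}\label{arch}
\text{under }\Sigma_{v,v_*},\ e\cdot v'\text{ is uniformly distributed on an interval of length }|z|.
\end{equation}
Hence the ball of radius $r\le|z|$ centred at $v$ has mass $r^2/|z|^2$, and any ball of radius $r$ has mass at most $4r^2/|z|^2$.

\item[(ii)] Let $\|G\|_\Pi$ be the supremum, over unit vectors $e$, of the $L^\infty$ norm of the image of $G$ under $v\mapsto e\cdot v$. Let $\rho_G$ be the mass of $G$. Then
\begin{equation}\label{carl}
\|Q^+(F,G)\|_\Pi\le\rho_F\rho_G,\qquad
Q^+(F,G)(v)\le\frac{\|G\|_\Pi}\pi\int\frac{F(dv_*)}{|v-v_*|}.
\end{equation}
The first bound is \eqref{arch}. The second is due to Carleman \cite{Car}: for smooth $G$, $\pi|v-v_*|Q^+(\delta_{v_*},G)(v)$ is the integral of $G$ over the plane through $v$ orthogonal to $v-v_*$, and mollification gives the general case. If $\|G\|_\Pi$ and all moments of $G$ are bounded, then H\"older's inequality gives
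\begin{equation}\label{neg}
\int\vv(1+|v_1|^{-3/4})\,G\le C.
\end{equation}

\item[(iii)] We have $|v'|^2,|v_*'|^2=R^2(1\pm t\,\sigma\cdot e)/2$ for some unit vector $e$ and $t\in[0,1]$. Convexity gives the Povzner inequality in Bobylev's form \cite{Bo},
\begin{equation}\label{povz}
\int(|v'|^k+|v_*'|^k)\,d\sigma\le\frac4{k+2}R^k\le\frac23R^k,\qquad k\ge4.
\end{equation}

\item[(iv)] If $\vv^2F\in L^1$ and the entropy production $D(F)=-\int Q(F,F)\log F\geq0$ vanishes, then $F$ is a Maxwellian or zero \cite{Vi}. Here $D$ is understood in its symmetrized form, with nonnegative integrand. Also, $Q^+(F,F)$ is bounded in $H^1(\R^3)$ when $\vv^4F$ is bounded in $L^2$; see Lions \cite{Li} and Bouchut-Desvillettes \cite{BD}.
\end{enumerate}

\subsection{Notations}
We write $\rho=\int F$, $v=(v_1,v_\perp)$, $w=v-e_1$ and $\mu=M_{[1,0,1]}$. We abbreviate $Q^+(F(x),F(x))$ to $Q^+(x)$, and put $h(F|M)=F\log(F/M)-F+M$. The total variation norm is $\|\cdot\|_1$. The distance $\dist(F,G)$ is the supremum of $\int\varphi\,(F-G)$ over $1$-Lipschitz $\varphi$ with $|\varphi|\le1$. On families with bounded moments it metrizes weak convergence and controls every moment. The positive constants $c$ and $C$ may change from line to line.

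\subsection{Main results}
The first theorem concerns the limit of infinite Mach number.

\begin{Theorem}\label{thm.lim}
Profiles exist for every $0\le\eps<3/5$, and they have the following properties.

\noindent(i) There are absolute constants $C_k$ such that every profile with $0<\eps<3/5$ satisfies
\begin{equation}\label{univ}
\sup_x\int\vv^kF(x)\le C_k,\qquad k\ge0.
\end{equation}
(ii) For each $\eps_1<3/5$ there is a function $\omega$, tending to zero at infinity, such that every profile with $0<\eps\le\eps_1$ satisfies
$$
\dist(F(x),M_\pm)\le\omega(|x|)\quad\text{for }\pm x\ge0.
$$
(iii) Every sequence of profiles with $\eps_j\downarrow0$ has a subsequence which converges in $\dist$, uniformly on $\R$, to a profile with $\eps=0$.
\end{Theorem}

The second theorem is Grad's decomposition.

\begin{Theorem}\label{thm.grad}
Every profile with $\eps=0$ has the form
\begin{equation}\label{ansatz}
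F(x)=\al(x)\,\de+H(x,v)\,dv,\qquad
\al(x)=\exp\Big(-\int_{-\infty}^x\!\int|v-e_1|H\,dv\,dx'\Big).
\end{equation}
The function $\al$ decreases strictly from $1$ to $0$. Moreover:

\noindent(i) $\|F(x)-\de\|_1\le Ce^{x/36}$ for $x\le0$. As $x\to+\infty$, $\al(x)\le Ce^{-cx}$ and $H(x)\to M_+$ in $L^1$.

\noindent(ii) $\sup_x\|\vv^kH(x)\|_{L^p}<\infty$ for all $k$ and all $1\le p<3$.

\noindent(iii) For every $x$ there is $c(x)>0$ such that
$$
c(x)\,r^2\le\int_{|v-e_1|<r}H(x,v)\,dv\le Cr^2,\qquad 0<r\le1/2 .
$$
In particular $H(x)\notin L^3$.
\end{Theorem}

The decomposition depends on the kernel. Part (i) below covers all the kernels of \cite{DL}, namely $-3<\gamma<-2s$ with $1/2\le s<1$. Part (ii) shows that a finite collision frequency is not enough.

\begin{Proposition}\label{prop.other}
(i) Let $B=|z|^\gamma b(\cos\theta)$, where $\theta$ is the angle between $z$ and $\sigma$, $b$ is supported in $\theta\le\pi/2$, and $\sin\theta\,b\sim\theta^{-1-2s}$ there. Assume $0<s<1$ and $\gamma+2s>-2$. Let $F=\al\de+H\ge0$ be a weak solution of $v_1\pa_xF=Q(F,F)$, with $\al$ bounded and $H$ as in Theorem \ref{thm.grad}(ii). Then $\al H=0$ almost everywhere.

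\noindent(ii) Let $B\equiv1$. Then a profile with $\eps=0$ has no atom at $e_1$ for any $x$.
\end{Proposition}

We add some remarks. Theorem \ref{thm.lim}(ii) says that the shock thickness, measured in upstream mean free paths, is bounded at large Mach number. Theorem \ref{thm.grad}(iii) says that $H$ behaves on average like $|v-e_1|^{-1}$, which confirms the presence of the singularity observed in \cite{CFG,TAC}. Existence at finite Mach number is included so that the statements about the limit are not empty; it is a by-product of the uniform estimates. We do not prove uniqueness, which is why subsequences appear. All profiles considered are axisymmetric, and as solutions of \eqref{VPB} they carry no electric field.

Let us explain the key points of the proof. Large solutions of the steady Boltzmann equation are usually controlled through the entropy production, as in Arkeryd-Nouri \cite{AN}. Here the total entropy production is of order $\log(1/\eps)$, and it diverges. Following \cite{AN}, we measure distance by $dy=\rho\,dx$. In this variable the constant momentum flux, together with the isotropy of collisions, bounds every moment of order at least two. What remains to be excluded is a very dense and cold layer at rest, and this is the main step. We use the entropy flux of only those particles which lie in a small ball around $v=0$. The faster particles knock such a layer out of the ball, at an entropy cost of order $\log\rho$. The particles they put back are, by Carleman's estimate, too spread out to compensate. The entropy of the beam never enters.

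The second point concerns the cold end. At $\eps=0$ the conservation laws give $\int v_1|w|^2F=0$, which forces the moments of $|w|$ to increase with their order. This turns the Povzner inequality into a Lyapunov inequality near $\de$. It shows that the beam is a repeller and that the hot precursor decays exponentially upstream. That decay is what allows the atom to survive.

The third point is the construction. Slab approximations of shocks appear in \cite{Go,CS}, and inequalities for the relative entropy flux in a half-space appear in \cite{BGH}. We leave the strength of the downstream inflow unknown, and fix it by asking for a small prescribed disturbance at the upstream wall. Since the inflow there is supersonic, the entropy flux shows that such a disturbance can only be caused by a shock.

Section \ref{sec.2} collects general properties of bounded solutions. Section \ref{sec.3} solves an approximate problem in a slab, and Section \ref{sec.4} proves the uniform estimates. Section \ref{sec.5} treats $\eps=0$ and proves Theorem \ref{thm.grad}. Section \ref{sec.6} proves Theorem \ref{thm.lim} and Proposition \ref{prop.other}.

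\section{Preliminaries}\label{sec.2}

For a bounded solution, $\nu(x,v)$ is continuous, Lipschitz in $v$, and at most $C\vv$. On the half-space where $(x-x_0)v_1>0$ we have Duhamel's formula
\begin{equation}\label{duh}
F(x)=e^{-\Lambda(x_0,x)}F(x_0)+\int_{[x_0,x]}\frac{e^{-\Lambda(x',x)}}{|v_1|}\,Q^+(x')\,dx',\qquad
\Lambda(x',x)=\frac1{|v_1|}\int_{[x',x]}\nu .
\end{equation}

Consider a family of axisymmetric measures with bounded moments and with mass bounded below, and a closed set $A\subset\R^3$. By compactness,
\begin{equation}\label{nondeg}
\nu\ge c\vv\text{ on }A,\text{ unless the closure of the family contains a point mass in }A.
\end{equation}
An axisymmetric point mass has $j_0j_2=j_1^2$, while $j_0j_2-j_1^2=\eps(3-\eps)$ for $J_\eps$. So the only one with flux $J_\eps$, $0\le\eps\le3/5$, is $\de$.

\begin{Lemma}\label{lem.comp}
Consider the bounded solutions on $\R$ with flux $J_\eps$, $0\le\eps\le3/5$, whose moments are bounded by a fixed sequence of constants. Their $v_1$-marginals have uniformly bounded density on $[-1/2,1/2]$, and
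\begin{equation}\label{hold}
\|F(x)-F(x')\|_1\le C|x-x'|^{1/2}.
\end{equation}
These solutions form a compact set for locally uniform convergence in $\dist$.
\end{Lemma}

\begin{proof}
By \eqref{nondeg}, $\nu\ge c\vv$ for $|w|\ge1/2$. Let $x_0\to\mp\infty$ in \eqref{duh} and use \eqref{carl}. For $0<|v_1|\le1/2$ the marginal is at most $\sup\rho^2\int_0^\infty|v_1|^{-1}e^{-ct/|v_1|}dt\le C$. The equation gives $\|v_1(F(x)-F(x'))\|_1\le C|x-x'|$. Splitting at $|v_1|=|x-x'|^{1/2}$ gives \eqref{hold}.

The Arzel\`a-Ascoli theorem now applies. The limits do not charge $\{v_1=0\}$. They solve the equation because $|z|\int(\varphi(v')-\varphi(v))d\sigma$ is continuous and of polynomial growth.
\end{proof}

We call a bounded solution \emph{regular} if $\nu\ge c\vv$ everywhere, and either it is defined on $\R$, or it is defined on $[0,\infty)$ with $F(0)=M_-$ on $\{v_1>0\}$ and $\eps>0$. In the second case we put $F=M_-$ for $x<0$. In both cases \eqref{duh} holds with $x_0=\mp\infty$ and without its first term, for $x$ in the original interval. The proof of \eqref{hold} also applies. For $0<a<1$ and $t>0$,
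\begin{equation}\label{kern}
|v_1|^{-1}e^{-2ct\vv/|v_1|}\le C_a|v_1|^{-a}\,t^{a-1}e^{-ct}.
\end{equation}
So regular solutions satisfy the hypothesis of the next lemma with $\al=0$.

\begin{Lemma}\label{lem.Lp}
Let $F=\al\de+H$ be a bounded solution, with $\al,H\ge0$. Suppose that for every $0<a<1$ there is $k_a\ge0$ such that
\begin{equation}\label{dom}
H(x)\le(1+|v_1|^{-a})\,G_a(x),\qquad G_a(x)=\int_\R k_a(x,x')Q^+(x')\,dx',
\end{equation}
and $\sup_x\int k_a(x,x')\rho_H(x')^\theta dx'<\infty$ for every $\theta>0$. Then $Q^+(x)$ and $\vv^kH(x)$ are bounded in $L^p$, for all $k$ and $1\le p<3$.

Suppose also that $\nu\ge c\vv$ on a half-line, and that $\al\to0$ at infinity along it. Then $H(x_j)$ is relatively compact in $L^1$ whenever $x_j$ tends to infinity along that half-line.
\end{Lemma}

\begin{proof}
Since $Q^+(\de,\de)=0$, we have $Q^+(F,F)\le2Q^+(F,H)$. Thus $\|Q^+(x')\|_\Pi$ and each moment of $Q^+(x')$ are $O(\rho_H(x')^{1/2})$. It follows that $\|G_a\|_\Pi$ and all moments of $G_a$ are bounded. By \eqref{carl}, $Q^+(F,G_a)$ is bounded in $L^p+L^\infty$ and in $L^1$, hence in $L^p$, for $p<3$.

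Take $q>1$ and $a=1/(2q)$. For $\varphi\ge0$, H\"older's inequality and \eqref{neg} give
$$
\int\varphi\,Q^+(F,H)\le C\Big(\int\varphi^{q'}Q^+(F,G_a)\Big)^{1/q'}
\Big(\int Q^+\big(F,(1+|v_1|^{-1/2})G_a\big)\Big)^{1/q}\le C\|\varphi\|_{L^{p'q'}}.
$$
The exponent $p'q'$ can be any number larger than $3/2$. So $Q^+(x')$ is bounded in $L^p$ for all $p<3$. Interpolation with $L^1$ improves this to $\|Q^+(x')\|_{L^p}\le C\rho_H(x')^\theta$ for some $\theta>0$. Hence $G_a$ is bounded in $L^p$. The same H\"older argument applied to \eqref{dom} bounds $H$ in $L^p$, and weights are inserted by interpolation with the moments.

For the last claim use \eqref{duh} with $x_0=x_j\mp\ell$. The first term has mass at most $Ce^{-c\ell}$. The part of $Q^+$ which involves $\al$ tends to zero in $L^1$, and $Q^+(H,H)$ is bounded in $H^1$. On compact subsets of $\{v_1\ne0\}$ the multipliers $|v_1|^{-1}e^{-\Lambda}$ are Lipschitz in $v$, uniformly for fixed $\ell$. Outside a large such set $H$ has small mass. Rellich's theorem concludes the proof.
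\end{proof}

\begin{Lemma}\label{lem.ent}
Let $F$ be a regular solution with $j_0\ne0$. For every Borel set $A\subset\R^3$,
\begin{equation}\label{locent}
\frac d{dx}\int_Av_1(F\log F-F)=\int_AQ(F,F)\log F .
\end{equation}
At each infinite end of its interval, $F(x)$ converges in $L^1$ to a Maxwellian with flux $J$. For any Maxwellian $M$, the quantity $\int v_1h(F|M)$ is nonincreasing in $x$, and it converges to its values at these limits. If $F$ is defined on $\R$ and is not constant, these two values are different.
\end{Lemma}

\begin{proof}
By \eqref{duh} and Lemma \ref{lem.Lp}, $F(\cdot,v)$ is absolutely continuous for almost every $v$, and $F$, $Q^+$ and $\nu F$ are bounded in $L^2$ and have bounded moments. So \eqref{locent} holds with $F+\kappa\mu$ in place of $F$ on the left and inside the logarithm. Let $\kappa\downarrow0$. The gain term converges monotonically, and the other terms converge by domination. This proves \eqref{locent}, and shows that $Q^+\log F$ is integrable in $v$, locally in $x$.

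In particular $\frac d{dx}\int v_1h(F|M)=-D(F)$. The entropy flux is bounded, so $\int D\,dx<\infty$. Given $|x_j|\to\infty$, choose $x_j'$ with $x_j'-x_j\to0$ and $D(F(x_j'))\to0$. By Lemma \ref{lem.Lp}, \eqref{hold} and Fatou's lemma, a subsequence of $F(x_j)$ converges in $L^1$ to a Maxwellian with flux $J$. There are at most two of these, so by continuity $F(x)$ converges. The $L^2$ and moment bounds give the convergence of the entropy flux.

If the two limiting values agree, then $D=0$ almost everywhere. Then $F(x)$ takes at most two values, so it is constant.
\end{proof}

The last lemma converts differential inequalities into local bounds.

\begin{Lemma}\label{lem.ode}
Let $Y$ be locally absolutely continuous and $\mathcal L\ge0$. Assume $Y'\le C_0-\mathcal L$, and $|Y|\le C_1$ wherever $\mathcal L\le2C_0$. Assume that either the interval is $[0,L]$ with $Y(0)\le C_1$ and $Y(L)\ge-C_1$, or it is $\R$ and $Y$ is bounded. Then $\int_I\mathcal L\le C_0+2C_1$ for every subinterval $I$ of length one.
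\end{Lemma}

\begin{proof}
We have $Y'\le-C_0$ wherever $|Y|>C_1$. A value $Y>C_1$ would therefore grow linearly to the left, and a value $Y<-C_1$ would decrease linearly to the right. Both are excluded. So $|Y|\le C_1$, and it remains to integrate over $I$.
\end{proof}

\section{The approximate system}\label{sec.3}

Fix $0<\eps<3/5$ and an integer $n\ge n_0$, where $n_0$ is a large absolute constant. Set
$$
\Phi(r)=\min(r,n),\qquad \xi=\operatorname{sgn}(v_1)\max(\Phi(|v_1|),1/n).
$$
Let $Q_n$ be the collision operator with kernel $\Phi(|z|)$. On $0\le y\le L=n$ we solve
\begin{equation}\label{app}
\xi\,\pa_yF=\frac{Q_n(F,F)}\rho,\qquad
F=F_{in}:=M_-+\lambda\mu\mathbf 1_{v_1<0}\ \text{ for incoming velocities},
\end{equation}
with an unknown parameter $\lambda\in[0,6]$. The flux $J=\int\xi(1,v_1,|v|^2)F$ is constant in $y$.

Let $\varphi_1=1$, $\varphi_2=v_1$, $\varphi_3=|v|^2$, and let $(\varphi_i)_{i\ge4}$ be dense in the unit ball of $C_c(\R^3)$. We measure the disturbance at the upstream wall by
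$$
\mathcal G(F)=\sum_{i\ge1}2^{-i}\Big|\int\xi\varphi_i\,(F(0)-M_-)\Big|.
$$

\begin{Lemma}\label{lem.app}
For $0<\tau<1/4$, problem \eqref{app} has an axisymmetric solution $(F,\lambda)$ with $\mathcal G(F)=\tau$. Its entropy and moments are bounded on $[0,L]$, and $F\ge qM_-$ for some $q>0$. Its flux satisfies $|J-J_\eps|\le8\tau+C/n$.
\end{Lemma}

\begin{proof}
The constants in Steps 1 and 2 may depend on $n$ and $\eps$.

\medskip\noindent{\bf Step 1.} Put $\mathcal TF=F+Q_n(F,F)/(n\rho)$. This is either marginal of the symmetric function
$$
\frac1\rho\Big[\Big(1-\frac\Phi n\Big)F(v)F(v_*)+\frac\Phi n\int F(v')F(v_*')\,d\sigma\Big].
$$
So $\mathcal TF\ge0$, and it has the same mass and energy as $F$. Define $\mathcal E_0(F)=\int h(F|\mu)$, and $\mathcal E_k(F)=\int\vv^kF$ for $k=2,4,\dots$ Note that $\mathcal E_2\le C(1+\mathcal E_0)$. Jensen's inequality and the subadditivity of entropy give $\mathcal E_0(\mathcal TF)\le\mathcal E_0(F)$. From $\langle v'\rangle^k+\langle v_*'\rangle^k\le(\vv^2+\langle v_*\rangle^2)^{k/2}$ we get
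$$
\mathcal E_k(\mathcal TF)\le\mathcal E_k(F)+C_k\rho^{-1}\mathcal E_2(F)\mathcal E_{k-2}(F),\qquad k\ge4 .
$$

\medskip\noindent{\bf Step 2.} Given $(F,\lambda)$, let $\tilde F$ solve $\xi\pa_y\tilde F+n\tilde F=n\mathcal TF$ with inflow $F_{in}$. Explicitly,
$$
\tilde F(y,v)=\Big(1-\int k_v\,dy'\Big)F_{in}(v)+\int k_v(y,y')\,\mathcal TF(y',v)\,dy',
$$
where $k_v=n|\xi|^{-1}e^{-n|y-y'|/|\xi|}\mathbf 1_{(y-y')\xi>0}$. We have $k_v\le n^2$. Its integrals in $y$ and in $y'$ are at most $1-q$, with $q=e^{-n^2L}$. Hence $\tilde F\ge qM_-$, and by convexity
$$
\int_0^L\mathcal E_k(\tilde F)\le C_k+(1-q)\int_0^L\mathcal E_k(\mathcal TF),\qquad
\sup_y\mathcal E_k(\tilde F)\le C_k+n^2\int_0^L\mathcal E_k(\mathcal TF).
$$
Choose bounds for $\int_0^L\mathcal E_k$ and $\sup_y\mathcal E_k$ successively for $k=0,4,6,\dots$ Then choose a Lipschitz constant for $y\mapsto F(y)\in L^1$, using the equation for $\tilde F$. With these choices, the set $\mathcal K$ of axisymmetric $F\ge qM_-$ obeying all the bounds is mapped into itself.

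The set $\mathcal K$ is convex. By the Dunford-Pettis and Arzel\`a-Ascoli theorems it is compact in $C([0,L];L^1_{\rm weak})$. Weak $L^1$ convergence of $F(y)$ implies that of $F(y)\otimes F(y)$, and therefore that of $\mathcal TF(y)$. So $\tilde F$ and $\mathcal G(F)$ depend continuously on $(F,\lambda)$.

Let $\tilde\lambda$ be the point of $[0,6]$ nearest to $\lambda+\tau-\mathcal G(F)$. By the Schauder-Tychonoff theorem, $(F,\lambda)\mapsto(\tilde F,\tilde\lambda)$ has a fixed point, and it solves \eqref{app}. Either $\mathcal G(F)=\tau$, or $\lambda=0$ and $\mathcal G(F)>\tau$, or $\lambda=6$ and $\mathcal G(F)<\tau$.

\medskip\noindent{\bf Step 3.} We exclude the last two cases. Both $F$ and $Q_n^+\le n\rho\,\mathcal TF$ have finite entropy and moments, and $F\ge qM_-$. So the equation may be multiplied by $\log F$, and $\int\xi h(F|M_-)$ is nonincreasing. If $\lambda=0$, this quantity is $\le0$ at $y=0$ and $\ge0$ at $y=L$. So it vanishes at $y=0$, which gives $F(0)=M_-$ and $\mathcal G(F)=0$.

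If $\lambda=6$, evaluate $j_1$ at $y=L$. For $n\geq n_0$ we get $j_1\ge6\int_{v_1<0}\xi v_1\mu\ge\int\xi v_1M_-+1$, so $\mathcal G(F)\ge1/4$.

Thus $\mathcal G(F)=\tau$. The bound on $J$ follows because $|\xi-v_1|\le(1+v_1^2)/n$.
\end{proof}

\section{The a priori estimates}\label{sec.4}

All constants in this section are independent of $\eps$, $n$, $\tau$ and $F$.

\begin{Proposition}\label{prop.apr}
There are $\tau_0,n_0>0$ with the following property. Let $0<\eps<3/5$, and let $F$ be either
\begin{enumerate}
\item[(a)] the solution of Lemma \ref{lem.app} with $\tau\le\tau_0$ and $n\ge n_0$, or
\item[(b)] a bounded solution on $\R$ with flux $J_\eps$.
\end{enumerate}
Then $\int\vv^kF\le C_k$ for all $k\ge0$ at every point, and the collision frequency is at least $c$ on $\{|w|\ge1/2\}$.
\end{Proposition}

\begin{proof}
In case (b), $F$ is regular by \eqref{nondeg}. We set $dy=\rho\,dx$, $n=\infty$, $\xi=v_1$ and $F_{in}=0$. In both cases every supremum below is known to be finite, and
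$$
\xi\pa_yF=q^+-\bar\nu F,\qquad q^+=\rho^{-1}Q_n^+(F,F),\qquad
\bar\nu=\nu/\rho,\qquad \nu=\int\Phi(|z|)F(v_*)\,dv_*.
$$
We may assume $j_0,j_2\ge1/2$ and $j_1\le2$. The moments of $F_{in}$ are bounded, and $F_{in}\le Ce^{-|v|^2/4}$ for $|w|\ge1/2$. Since $j_0\le\rho/n+\sqrt{\rho j_1}$, we have $\rho\ge c$. For half of the rotations of $v_*$ about $e_1$ we have $|z|\ge|v_\perp|$. So axisymmetry gives
\begin{equation}\label{axi}
\bar\nu\ge\tfrac12\Phi(|v_\perp|).
\end{equation}
The letter $I$ denotes any interval of length one. The proof has five steps.

\medskip\noindent{\bf Step 1.} \emph{From averaged to pointwise bounds.}
Let $p(r)=1$, or $p(r)=r^k\Phi(r)^{1/2}$ with $k\ge1$, and put $N(y)=\int p(|v|)\Phi(|v|)^{1/2}F$. We claim that
\begin{equation}\label{mean}
N(y)\le C+C\int_{|y'-y|\le1}|y-y'|^{-1/2}N(y')\,dy'.
\end{equation}
Use Duhamel's formula starting at distance $t_0$ upstream along the characteristic, or at the boundary if that is closer. Averaging over $t_0\in(0,1)$, the initial terms contribute at most $C+\int_{|y'-y|\le1}N$.

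For the source term note that $\Phi(|v|)\le\Phi(|v_\perp|)+|\xi|$. Hence, for $t\le1$,
$$
|\xi|^{-1}e^{-t\Phi(|v_\perp|)/2|\xi|}\le C\big(t\,\Phi(|v|)\,|\xi|\big)^{-1/2}.
$$
By \eqref{arch},
\begin{equation}\label{half}
\Phi(|z|)\int|\xi(v')|^{-1/2}d\sigma\le C\Phi(|z|)^{1/2}.
\end{equation}
Since $|v'|,|z|\le2\max(|v|,|v_*|)$, this gives $\int p\,|\xi|^{-1/2}q^+\le CN$. Together with \eqref{axi}, it proves \eqref{mean}.

Splitting the integral in \eqref{mean} at a small value of $|y-y'|$, and absorbing the inner part, we obtain
\begin{equation}\label{sup}
\sup N\le C+C\sup_I\int_IN\,dy .
\end{equation}

\medskip\noindent{\bf Step 2.} \emph{Moments of order at least two.}
Put $N_k=\int\Phi(|v|)|v|^kF$. Test the equation with $|v_1|$. The flux $\int\xi|v_1|F$ is at most $j_1$ in absolute value. By \eqref{arch}, $\int|v_1'|d\sigma\ge|z|/4$. Also $\Phi(|z|)|v_1|\le\frac18\Phi(|z|)|z|+8\,\xi v_1$. Therefore
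$$
\frac d{dy}\int\xi|v_1|F\ge\frac1{8\rho}\iint\Phi(|z|)|z|F(v)F(v_*)-8j_1
\ge\frac1{16}\int\Phi(|v_\perp|)|v_\perp|F-8j_1,
$$
where the last step uses axisymmetry as in \eqref{axi}. Since $\int\Phi(|v_1|)|v_1|F\le j_1$, we get $\int_IN_1\le C$. By \eqref{sup}, $N_1\le C$.

In particular $\rho^{-1}\int|v|F\le C$, so half of the mass lies in a fixed ball. Hence
\begin{equation}\label{large}
\bar\nu\ge c\,\Phi(|v|)\quad\text{for }|v|\ge K_0 .
\end{equation}

Now let $k\ge4$ be even and $Y=\int\xi|v|^kF$. Use \eqref{povz}, the bound $R^k\le|v|^k+|v_*|^k+C(|v|^{k-1}|v_*|+|v||v_*|^{k-1})$, and $\Phi(|z|)\le\Phi(|v|)+\Phi(|v_*|)$. We find
$$
Y'\le-\frac13\int\bar\nu|v|^kF+C\int(1+\Phi(|v|))|v|^{k-1}F\le C-cN_k .
$$
In the last inequality, large velocities are handled by \eqref{large} and bounded velocities by $N_1\le C$. We also have $|Y|\le C(1+N_k)$. In case (a), $Y(0)\le C$ and $Y(L)\ge-C$, because outgoing particles contribute with the favourable sign. Lemma \ref{lem.ode} and \eqref{sup} give $N_k\le C$. Thus
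\begin{equation}\label{mom}
\int|v|^2\vv^kF\le C_k\quad\text{for all }k\ge0 .
\end{equation}

\medskip\noindent{\bf Step 3.} \emph{Lower bounds.}
By \eqref{mom}, $\frac12\le j_2\le C(r_1+1/n)+C(\int_{|v|\ge r_1}F)^{1/2}$ for every $r_1>0$. So we can fix $r_1\le1/4$ such that, for $n\ge n_0$,
\begin{equation}\label{carrier}
\int_{|v|\ge r_1}F\ge c .
\end{equation}
Next let $|v|\le K_0$ and $\psi(v)=(v_1,v_\perp,|v|^2)$. Splitting at $|v_*|=K$ and using \eqref{mom},
$$
|(j_1,0,j_2)-j_0\psi(v)|=\Big|\int\xi(v_*)(\psi(v_*)-\psi(v))F(v_*)\,dv_*\Big|\le C_K\nu(v)+C/K .
$$
For $J=J_\eps$ with $0\le\eps\le3/5$, the left side vanishes only when $\eps=0$ and $v=e_1$. So it is bounded below on $\{|w|\ge1/2\}$ if $\tau_0$ and $1/n_0$ are small. Taking $K$ large, and using \eqref{large} for $|v|\ge K_0$, we get
\begin{equation}\label{nulow}
\nu\ge c\quad\text{for }|w|\ge1/2 .
\end{equation}

Put $r_0=r_1/2\le1/8$ and
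$$
\mathcal O=\{|v|\le r_0\},\qquad\mathcal B=\{|w|<1/2\},\qquad
\mathcal C=\{|v|\ge r_0/2\}\setminus\mathcal B .
$$
Then $\bar\nu\ge c(1+|\xi|)$ on $\mathcal C$. For $|v|\ge K_0$ this is \eqref{large}. For $|v|\le K_0$ and $\rho$ bounded it is \eqref{nulow}. For $\rho$ large it holds because, by \eqref{mom}, half of the mass lies in $\{|v_*|\le r_0/4\}$.

Duhamel's formula now gives
\begin{equation}\label{domC}
F\mathbf 1_{\mathcal C}\le(1+|v_1|^{-1/2})\,G,\qquad
G=Ce^{-|v|^2/4}+C\int\frac{e^{-c|y-y'|}}{|y-y'|^{1/2}}\,\tilde q(y')\,dy'.
\end{equation}
Here $\tilde q=\rho^{-1}\iint_{R\ge r_0/2}|z|\Sigma_{v,v_*}F(v)F(v_*)$, since only pairs with $R\ge r_0/2$ can produce a velocity in $\mathcal C$. By \eqref{arch} and \eqref{mom}, $\|G\|_\Pi$ and all moments of $G$ are bounded.

\medskip\noindent{\bf Step 4.} \emph{The localized entropy inequality.}
Define
$$
S=\int_{\mathcal O}\xi(F\log F-F),\qquad g=\mathbf 1_{\mathcal O}\log^+F,\qquad
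\mathcal L=\frac1\rho\int Fg .
$$
We have $S'=\rho^{-1}\int_{\mathcal O}Q_n(F,F)\log F$, by \eqref{locent} in case (b). The quantity $R$ is conserved in a collision. For $R\le r_0$ all four velocities lie in $\mathcal O$, so these collisions give a nonpositive contribution by the H-theorem. Since $\int_{\mathcal O}\bar\nu F\log^-F\le C$, we obtain
\begin{equation}\label{Sprime}
S'\le C+\mathrm{Gain}-\mathrm{Loss},
\end{equation}
where
\begin{align*}
\mathrm{Gain}&=\frac1\rho\iiint_{R>r_0}\Phi(|z|)F(v)F(v_*)\,g(v')\,d\sigma dvdv_*,\\
\mathrm{Loss}&=\frac1\rho\iint_{R>r_0}\Phi(|z|)F(v)F(v_*)\,g(v)\,dvdv_* .
\end{align*}
By \eqref{carrier}, $\mathrm{Loss}\ge c\mathcal L$. The pairs with $R>r_0$ are of three kinds.

\emph{Both velocities lie in $\mathcal B$.} Then $|v'-e_1|^2<1/2$. So $v'\notin\mathcal O$, and there is no gain.

\emph{One velocity lies in $\mathcal C$.} By \eqref{domC} the gain is at most $2\int g\,Q^+(F/\rho,(1+|v_1|^{-1/2})G)$. We use Young's inequality
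$$
(1+|v_1|^{-1/2})\,g(v')\le C(1+|v_1|^{-3/4})+Cg(v')^3 .
$$
The first part contributes at most $C$, by \eqref{neg}. By \eqref{carl}, the second contributes at most
$$
C\sup_{v_*}\int_{\mathcal O}\frac{g^3}{|v-v_*|}\,dv\le C\|g^3\|_{L^2}.
$$
This is bounded, because $g\le\log^+(v_1^2F)+2\log(1/|v_1|)$ on $\mathcal O$ and $\int v_1^2F\le C$.

\emph{One velocity lies in $\mathcal B$ and the other in $\{|v|<r_0/2\}$.} At the cost of a factor $2$, let $v_*\in\mathcal B$ and $|v|<r_0/2$. We use
$$
F(v)g(v')\le\mathbf 1_{\mathcal O}(v')\big[F(v)g(v)+F(v')\big].
$$
Here $|z|\ge7/16$, and $\mathcal O$ lies in the ball of radius $3r_0/2$ around $v$. So $\Sigma_{v,v_*}(\mathcal O)\le12r_0^2\le1/4$, and the first term contributes at most $\frac12\mathrm{Loss}$. By \eqref{carl}, $Q^+(\delta_{v_*},\mathbf 1_{\mathcal O})\le C$ on $\mathcal O$. So the second term contributes at most $C\rho^{-1}\int_{\mathcal B}F\int_{\mathcal O}F\le C$.

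Altogether, \eqref{Sprime} becomes
$$
S'\le C-c\mathcal L .
$$
By \eqref{mom}, $\int_{\mathcal O}F\ge\rho-C$. Jensen's inequality then gives $\log^+\rho\le C(1+\mathcal L)$. Consequently a bound on $\mathcal L$ implies bounds on $\rho$ and on $|S|$. In case (a), $S(0)\le C$ and $S(L)\ge-C$, because $F_{in}$ is bounded on $\mathcal O$ and $F\log F-F\ge-1$. Lemma \ref{lem.ode} yields
\begin{equation}\label{logrho}
\int_I\log^+\rho\,dy\le C .
\end{equation}

\medskip\noindent{\bf Step 5.} \emph{The density.}
Take $p=1$ in Step 1. Then $N=\int\Phi(|v|)^{1/2}F\le\rho+C$. By \eqref{logrho}, the set $\{\rho>K\}$ has measure at most $C/\log K$ in any unit interval. So \eqref{mean} gives
$$
\sup N\le CK+C(\log K)^{-1/2}\sup N .
$$
Taking $K$ large, we obtain $N\le C$.

Finally pass to the variable $x$, with $dx=dy/\rho$, so that $\xi\pa_xF=Q_n^+-\nu F$. The mass in $\{|v_1|>1/2\}$ is bounded by \eqref{mom}. On $\{|v_1|\le1/2\}$ we have $\nu\ge c$, and we apply Duhamel's formula over a length $\ell$. We use $e^{-ct/|\xi|}\le C(|\xi|/t)^{1/2}$, the bound $\int|\xi|^{1/2}F\le N+n^{-1/2}\rho$, and \eqref{half}. This gives
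$$
\sup\rho\le C+C\ell^{-1/2}\big(\sup N+n^{-1/2}\sup\rho\big)+C\ell^{1/2}\sup N\,\sup\rho .
$$
Choose $\ell$ small and then $n_0$ large. We get $\rho\le C$. With \eqref{mom} and \eqref{nulow}, this proves the proposition.
\end{proof}

\section{Dynamics near the cold beam}\label{sec.5}

In this section $F$ is a bounded solution on $\R$ with flux $J_0=(1,1,1)$. Constants may depend on $F$. Put
$$
m_k=\int|w|^kF,\qquad\beta=m_1+4m_2,\qquad Z=-\int v_1|w|^4F .
$$
Then $m_1=\nu(x,e_1)$, and $\beta(x)=0$ if and only if $F(x)=\de$. The value of the flux gives
\begin{equation}\label{ident}
\rho=1+\int w_1^2F,\qquad\int v_1|w|^2F=0 .
\end{equation}

\begin{Lemma}\label{lem.Z}
We have $m_2\le m_3\le m_4\le m_5$. Wherever $\beta\le1/2$,
\begin{equation}\label{Z}
Z'\ge m_5/6\ge|Z|/12 .
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{ident}, $m_2=-\int w_1|w|^2F\le m_3$. The other inequalities follow because $k\mapsto m_k$ is log-convex. In particular $|Z|\le m_4+m_5\le2m_5$. Apply \eqref{povz} with $k=4$ in the variable $w$, and use $|w|-|w_*|\le|z|\le|w|+|w_*|$. We get
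\begin{align*}
Z'&\ge\iint|z|\Big(\frac13|w|^4-\frac23|w|^2|w_*|^2\Big)F(dv)F(dv_*)\\
&\ge\frac13(\rho m_5-m_1m_4)-\frac43m_2m_3\ge\frac13m_5(1-\beta).\qedhere
\end{align*}
\end{proof}

The next lemma says that a solution which has left the beam never comes back.

\begin{Lemma}\label{lem.rep}
Suppose $F\not\equiv\de$.

\noindent(i) For every $x$, $F(x)$ charges $\{v_1<0\}$. In particular $\beta>0$.

\noindent(ii) There is no half-line $[x_0,\infty)$ on which $\beta\le1/2$.

\noindent(iii) For each $\eta\in(0,1/2]$ there is $\eta'>0$ such that $\beta(x_0)\ge\eta$ implies $\beta\ge\eta'$ on $[x_0,\infty)$.
\end{Lemma}

\begin{proof}
(i) If $m_2(x_0)>0$, then by \eqref{ident} the measure $F(x_0)$ charges both $\{v_1>0,\ w\ne0\}$ and $\{v_1<0\}$. By \eqref{duh}, the first set is charged for all $x>x_0$ and the second for all $x<x_0$. So $m_2>0$ everywhere, and \eqref{ident} gives the claim.

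(ii) Suppose there is such a half-line. Since $Z$ is bounded, \eqref{Z} forces $Z\le0$ and $|Z(x)|\le Ce^{-x/12}$. Therefore
\begin{equation}\label{fwd}
\int_x^\infty m_2\le\int_x^\infty m_5\le Ce^{-x/12},
\end{equation}
and $m_1\le\sqrt{\rho m_2}$ is integrable at $+\infty$.

Fix $r<1/2$ with $2r\sup\rho<1/12$, and let $A=\{0<|w|<r\}$. On a set of $x$ of positive measure we have $m_2<r^2/4$, so that $F(x)$ charges $\{|w|<r/2\}$. By (i), $F(x)$ is not a point mass. Hence $Q^+(x)$ charges $A$ for these $x$, and by \eqref{duh} some $F(x_1)$ charges $A$. On $A$ we have $\nu/v_1\le2(\rho r+m_1)$. Using \eqref{duh} again, $m_2(x)\ge c\exp(-2rx\sup\rho)$ for $x\ge x_1$. This contradicts \eqref{fwd}.

(iii) Otherwise there are translates $F^j$ of $F$ and points $x_j>0$ such that $\beta^j(0)=\eta$, $\beta^j\le\eta$ on $[0,x_j]$, and $\beta^j(x_j)\to0$. Pass to a limit by Lemma \ref{lem.comp}. The limit contradicts (i) if $x_j$ stays bounded, and (ii) if $x_j\to\infty$.
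\end{proof}

\begin{Proposition}\label{prop.class}
A bounded solution on $\R$ with flux $J_0$ is $\de$, or $M_+$, or a profile.
\end{Proposition}

\begin{proof}
Suppose $\inf\beta>0$. Then $F$ is regular by \eqref{nondeg}. The only Maxwellian with flux $J_0$ is $M_+$, since the other root $u=1$ has $T=0$. So $F\equiv M_+$ by Lemma \ref{lem.ent}.

Suppose $\inf\beta=0$ and $F\not\equiv\de$. By Lemma \ref{lem.rep}, $\beta$ is bounded below on $[0,\infty)$, and $\liminf_{x\to-\infty}\beta=0$. By Lemma \ref{lem.rep}(iii) this lower limit is a limit, so $F(x)\to\de$ as $x\to-\infty$. Any limit of translates $F(x_j+\cdot)$ with $x_j\to+\infty$ has $\inf\beta>0$, and so equals $M_+$. Hence $F(x)\to M_+$ as $x\to+\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.grad}]
Let $\al(x)$ be the mass of $F(x)$ at $e_1$, and put $H=F-\al\de$. Since $Q^+$ has no atoms, $\al'=-m_1\al$.

\medskip\noindent{\bf Step 1.} \emph{The atom.}
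Near $-\infty$ we have $\beta\le1/2$, and $Z\to0$. By \eqref{Z}, $0\le Z(x)\le Ce^{x/12}$ there. So for $x\le0$,
\begin{equation}\label{back}
\int_{-\infty}^xm_2\le Ce^{x/12},\qquad\int_{-\infty}^xm_1\le Ce^{x/24}.
\end{equation}
For small $r$ choose $x_r\in[-r^{-1/2}-1,-r^{-1/2}]$ with $m_2(x_r)\le C\exp(-r^{-1/2}/12)$. The mass of $F(x_r)$ in $\{|w|\le r\}$ is at least $1-m_2(x_r)/r^2$, which tends to $1$ as $r\to0$. By \eqref{duh}, for fixed $x$,
$$
F(x)(\{|w|\le r\})\ge(1-o(1))\exp\Big(-\frac1{1-r}\int_{x_r}^x(m_1+Cr)\,dx'\Big).
$$
Since $r|x_r|\to0$, we obtain $\al(x)\ge\exp(-\int_{-\infty}^xm_1)$. On the other hand $\al\le\rho\to1$ at $-\infty$, so equality holds. This is the formula in \eqref{ansatz}.

We know that $m_1>0$ everywhere and $m_1\ge c$ on $[0,\infty)$. So $\al$ decreases strictly, and $\al\le Ce^{-cx}$ for $x\geq0$.

By \eqref{ident}, $0\le\rho-1\le m_2$. By \eqref{hold}, $\rho$ is H\"older continuous with exponent $1/2$. So \eqref{back} gives $(\rho(x)-1)^3\le Ce^{x/12}$. Therefore
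\begin{equation}\label{rhoH}
\rho_H(x)\le\|F(x)-\de\|_1=(\rho-1)+2(1-\al)\le Ce^{x/36},\qquad x\le0 .
\end{equation}

\medskip\noindent{\bf Step 2.} \emph{The remainder.}
By \eqref{nondeg}, $\nu\ge c\vv$ if $|w|\ge1/2$ or $x\ge0$. Let $x_0\to\mp\infty$ in \eqref{duh}, restricted to $\{w\ne0\}$. The first term disappears: by \eqref{rhoH} for $v_1>0$, and by the lower bound on $\nu$ for $v_1<0$. For $|w|\ge1/2$ we estimate the kernel by \eqref{kern}. For $|w|<1/2$ the kernel is at most $2e^{-c|x-x'|}+2\cdot\mathbf 1_{x'<0}$. So \eqref{dom} holds with
$$
k_a(x,x')=C_a(1+|x-x'|^{a-1})e^{-c|x-x'|}+2\cdot\mathbf 1_{x'<0}.
$$
The integrability condition of Lemma \ref{lem.Lp} follows from \eqref{rhoH}. That lemma gives (ii). It also upgrades the weak convergence $H(x)\to M_+$ to convergence in $L^1$, which completes (i).

\medskip\noindent{\bf Step 3.} \emph{The singularity.}
Let $B_r=\{|w|<r\}$ with $r\le1/2$. By \eqref{arch} and (ii), for some $\theta>0$,
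$$
Q^+(x')(B_r)\le8r^2\rho\,\sup_{v_*}\int\frac{H(x',v)}{|v-v_*|}\,dv\le Cr^2\rho_H(x')^\theta .
$$
Integrating against the kernel of Step 2 gives the upper bound in (iii). Also
$$
Q^+(x')(B_r)\ge2\al(x')\,r^2\int_{|w|\ge1}\frac{H(x',v)}{|w|}\,dv ,
$$
and the last integral is positive by Lemma \ref{lem.rep}(i). Integrating over $x-1\le x'\le x$ in \eqref{duh} gives the lower bound. A function in $L^3$ has integral $o(r^2)$ over $B_r$, so $H(x)\notin L^3$.
\end{proof}

\section{Proof of the main results}\label{sec.6}

\begin{Lemma}\label{lem.ex}
Let $0<\eps<3/5$. Then a profile exists. Every bounded solution on $\R$ with flux $J_\eps$ is $M_-$, or $M_+$, or a profile.
\end{Lemma}

\begin{proof}
Put $\mathcal H(F)=\int v_1h(F|M_-)$.

\medskip\noindent{\bf Step 1.} \emph{Maxwellians.}
For $J$ near $J_\eps$ there are exactly two axisymmetric Maxwellians $M_\pm^J$ with flux $J$, and $M_\pm^J\to M_\pm$ as $J\to J_\eps$. Write $M_-^J=M_-e^g$, where $g$ is a small element of the span of $1,v_1,|v|^2$. Then
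$$
\mathcal H(M_-^J)=\frac12\int v_1g^2M_-+O(|g|^3).
$$
The functions $1$, $w_1/\sqrt\eps$ and $(|w|^2/\eps-3)/\sqrt6$ are orthonormal in $L^2(M_-)$. In this basis the form $\int v_1g^2M_-$ has eigenvalues $1$ and $1\pm\sqrt{5\eps/3}$. They are all positive because $\eps<3/5$. Hence
\begin{equation}\label{super}
\mathcal H(M_-^J)\ge0\quad\text{for $J$ near }J_\eps .
\end{equation}

\medskip\noindent{\bf Step 2.} \emph{The half-line.}
Fix a small $\tau$ and take the solutions of Lemma \ref{lem.app}, written in the variable $x$. By Proposition \ref{prop.apr}, their moments are bounded and the length of their interval tends to infinity with $n$. The proof of Lemma \ref{lem.comp} applies to them, with the inflow as initial term in Duhamel's formula. It gives the marginal bound and \eqref{hold}, uniformly in $n$ and $\tau$.

Along a subsequence $n\to\infty$ we obtain a bounded solution $F^\tau$ on $[0,\infty)$. It satisfies $F^\tau(0)=M_-$ on $\{v_1>0\}$ and $|J-J_\eps|\le8\tau$. It also satisfies $\mathcal G(F^\tau)=\tau$, with $v_1$ in place of $\xi$. For small $\tau$ we have $j_0j_2\ne j_1^2$, so $F^\tau$ is regular. Since $F^\tau(0)\ne M_-$,
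$$
\mathcal H(F^\tau(0))=-\int_{v_1<0}|v_1|\,h(F^\tau(0)|M_-)<0 .
$$
By Lemma \ref{lem.ent}, $F^\tau(x)$ converges as $x\to+\infty$ to a Maxwellian with flux $J$ and $\mathcal H<0$. By \eqref{super}, this Maxwellian is $M_+^J$. Letting $\tau\to0$, we also see that $\mathcal H(M_+)\le0=\mathcal H(M_-)$.

\medskip\noindent{\bf Step 3.} \emph{The line.}
As $\tau\to0$, the condition $\mathcal G(F^\tau)=\tau$ and the marginal bound give $F^\tau(0)\to M_-$ weakly. So for small $\tau$ there is a point $x_\tau>0$ where the density of $F^\tau$ equals $(1+\rho_+)/2$. Extend $F^\tau$ by $M_-$ to $x<0$. The jump at $x=0$ tends to zero in $\dist$. Hence a subsequence of $F^\tau(x_\tau+\cdot)$ converges locally uniformly to a bounded solution on $\R$ with flux $J_\eps$.

Any bounded solution on $\R$ with flux $J_\eps$ is regular. By Lemma \ref{lem.ent} it is $M_-$ or $M_+$, or else it connects these two states with a strict decrease of $\mathcal H$. Since $\mathcal H(M_+)\le\mathcal H(M_-)$, in the last case it goes from $M_-$ to $M_+$. The solution just constructed has density $(1+\rho_+)/2$ at $x=0$, so it is a profile.
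\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.lim}]
Existence for $\eps>0$ is Lemma \ref{lem.ex}, and (i) is case (b) of Proposition \ref{prop.apr}.

Let $F^j$ be profiles with $0<\eps_j\le\eps_1$ and end states $M_\pm^j$. By (i) and Lemma \ref{lem.comp}, after extracting a subsequence, $\eps_j\to\eps\in[0,\eps_1]$ and $F^j\to F$ locally uniformly. The density of $F$ at $x=0$ is $(1+\rho_+)/2$. So $F$ is a profile, by Lemma \ref{lem.ex} or Proposition \ref{prop.class}. Choosing $\eps_j\to0$ proves existence for $\eps=0$.

Suppose that (ii) fails downstream. Then we may assume $\dist(F^j(x_j),M_+^j)\ge\eta$ for some $x_j\to+\infty$, where $0<\eta<\dist(M_-,M_+)/2$. Since $F(x)\to M_+$, a diagonal argument gives points $x_j'<x_j$ such that $F^j(x_j'+\cdot)\to M_+$ locally uniformly. Let $x_j''$ be the first point after $x_j'$ at which $\dist(F^j,M_+^j)=\eta$. Then $x_j''-x_j'\to\infty$.

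A limit of $F^j(x_j''+\cdot)$ is a bounded solution with flux $J_\eps$. It is at distance $\eta$ from $M_+$ at $x=0$, and at distance at most $\eta$ for all $x\le0$. So it is not $M_-$, not $M_+$, and not a profile. This contradicts Lemma \ref{lem.ex} or Proposition \ref{prop.class}. The same argument, with the two ends exchanged, applies upstream. This proves (ii).

Finally, locally uniform convergence together with (ii) gives uniform convergence on $\R$, which is (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.other}]
(i) The weak formulation, for $\varphi\in C_c^2$, reads
$$
\frac d{dx}\int v_1\varphi F=\frac12\iint A\varphi\,F(dv)F(dv_*),\quad
A\varphi=\int B\,[\varphi(v')+\varphi(v_*')-\varphi(v)-\varphi(v_*)]\,d\sigma .
$$
The azimuthal angle is integrated first, and $A\varphi=0$ on the diagonal. Take $\varphi_r=\varphi(w/r)$, where $0\le\varphi\le1$, $\varphi(0)=1$, and $\varphi$ is supported in the unit ball. The azimuthal average of the bracket is $O(\min(1,\theta^2|z|^2/r^2))$. Hence $r^{2s}|A\varphi_r|\le C|z|^{\gamma+2s}$. This majorant is integrable off the diagonal against $F\otimes F$, by the bounds on $H$ and because $\gamma+2s>-2$.

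If $v,v_*\ne e_1$, small angles do not contribute when $r$ is small, so $r^{2s}A\varphi_r\to0$. If $v=e_1\ne v_*$ and $r$ is small, the bracket equals $\varphi_r(v')-1$. This is nonpositive, and equals $-1$ for $|z|\sin(\theta/2)\ge r$. So $\limsup r^{2s}A\varphi_r\le-c|z|^{\gamma+2s}$.

Multiply the equation by $r^{2s}$, test it with a nonnegative function of $x$, and let $r\to0$. The left side tends to zero. Fatou's lemma gives $\al\int|w|^{\gamma+2s}H\,dv=0$ for almost every $x$.

(ii) Now $\nu=\rho$, and the mass $\al$ at $e_1$ satisfies $\al'=-\al(\rho-\al)$. Suppose $\al\not\equiv0$. Then $\rho-\al$ is integrable at $-\infty$, so $\al\to1$ there. By \eqref{ident}, $\rho\ge1$. Hence $(1-\al)'\ge\frac34(1-\al)$ near $-\infty$, and
$$
\int_{-\infty}^x(\rho-\al)\le\tfrac43(1-\al(x))\le Ce^{3x/4}.
$$
On the other hand, $F(x_1)$ charges $\{v_1\le-2\}$ for large $x_1$, since $F\to M_+$. Duhamel's formula and $\rho(-\infty)=1$ give
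$$
\rho-\al\ge c\exp\Big(-\frac12\int_x^{x_1}\rho\Big)\ge ce^{2x/3}
$$
near $-\infty$. These two bounds are incompatible.
\end{proof}

We end with what is left open. Uniqueness of the profile would remove the subsequence in Theorem \ref{thm.lim}(iii). For the kernels of \cite{DL}, Proposition \ref{prop.other} rules out Grad's decomposition, but it does not decide whether an infinitely strong shock without an atom exists. Our a priori estimates do not extend directly to that case. They use the splitting of $Q$ into gain and loss, and the fact that the mean free path of hard spheres does not depend on the velocity scale.

\end{document}
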